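\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cx}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\mf}[1]{\mathbf{#1}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Degeneration of flat connections of arbitrary rank]{On the degeneration of flat connections of arbitrary rank: uniform estimates and geometry of the limit}
\author{Claude}
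\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study solutions of rank $r$ to the system
\[
F_\nabla+\phi\wedge\phi=0,\qquad d_\nabla\phi=0,\qquad d_\nabla^*\phi=0
\]
on a closed Riemannian manifold of dimension $n$, as $t=\|\phi\|_{L^2}\to+\infty$. For $r=2$ and $n=3,4$, Taubes showed that the limits are $\mathbb Z/2$ harmonic $1$-forms. We treat every rank and every dimension. The eigenvalues of $\phi/t$ satisfy H\"older bounds independent of $t$, and a subsequence converges to an $r$-valued $1$-form which is harmonic outside a closed set of codimension at least two. Away from this set the bundle splits according to the sheets of the limit, with exponentially small errors. If the sheets are simple, the connections converge smoothly there, modulo gauge.
\end{abstract}

\maketitle

\section{Introduction}

This paper describes how the solutions of
\begin{equation}\tag{S}\label{S}
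F_\nabla+\phi\wedge\phi=0,\qquad d_\nabla\phi=0,\qquad d_\nabla^*\phi=0
\end{equation}
degenerate when $t:=\|\phi\|_{L^2(M)}\to+\infty$. Here $(M,g)$ is a closed connected Riemannian manifold of dimension $n\ge2$, $\nabla$ is a unitary connection on a Hermitian bundle $V$ of rank $r$, and $\phi$ is a $1$-form with values in the self-adjoint endomorphisms of $V$. The first two equations say that $D=\nabla+\phi$ is flat, and the third that the Hermitian metric is harmonic. Every semisimple representation $\pi_1(M)\to GL(r,\Cx)$ arises in this way \cite{Cor,Don}, and for $n=2$ one obtains Hitchin's equations \cite{Hit}. Solutions with bounded $t$ are compact modulo gauge, so the regime $t\to+\infty$ describes the ends of the character variety.

For traceless solutions of rank $2$ in dimensions $3$ and $4$, this regime is covered by the compactness theorems of Taubes \cite{T1,T2,T3}. Along a subsequence, $|\phi|/t$ converges uniformly to a H\"older continuous function. Its zero set has codimension at least two, and away from it $\phi/t$ converges to a two-valued harmonic $1$-form and $\nabla$ converges modulo gauge. These theorems were extended to other equations of Seiberg--Witten type in \cite{HW,WZ}, the convergence was improved in \cite{Par}, and the limit was related to actions on trees in \cite{HWZ}. To our knowledge, for $r\ge3$ and $n\ge3$ the corresponding questions have remained open on a general Riemannian manifold:
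\begin{itemize}
\item does the spectrum of $\phi/t$ have a modulus of continuity independent of $t$?
\item is its limit harmonic outside a set of codimension two?
\item what happens to the connection away from that set?
\end{itemize}
In rank two, a nonzero family of commuting traceless self-adjoint matrices has simple joint spectrum, so $|\phi|$ alone detects where the system becomes abelian. In higher rank the eigenvalues can collide in groups, and each group carries its own non-abelian problem.

Two lines of work give information in arbitrary rank. On Riemann surfaces and K\"ahler manifolds the spectral data are holomorphic, and one can use Simpson's main estimate \cite{Simp}; see Mochizuki \cite{Moc} and He \cite{He}. On any manifold, the rescaled harmonic metrics converge as maps of metric spaces to a harmonic map into a building \cite{KS}, whose singular set has codimension two \cite{GS,BDM}. That convergence does not control $\phi$ or $\nabla$ pointwise.

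Our approach comes from the study of phase separation. In an orthonormal frame, $\psi=\phi/t$ satisfies
\[
\Delta\psi_a=t^2\sum_b[\psi_b,[\psi_b,\psi_a]]+\sum_b\Ric_{ab}\psi_b .
\]
This is a matrix analogue of $\Delta u_i=\beta u_i\sum_{j\ne i}u_j^2$, with $\beta=t^2$ and with commutation in the role of segregation. For the latter system, uniform H\"older bounds are due to \cite{NTTV}, and Soave and Zilio \cite{SZ} analysed the solutions near the interface by the following scheme. At the radius $\rho$ where $\beta\rho^2H=1$, with $H$ the spherical mean of $|u|^2$, ordinary elliptic estimates apply. Almgren's frequency links this radius to all larger ones. Where some components dominate, the others are exponentially small and the system reduces to a smaller one. We carry this scheme over to \eqref{S}. The main addition is that the reduction can be made exact: we compare the solution with a direct sum of true solutions of lower rank, and argue by induction on $r$.

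\subsection{Main results: uniform estimates}

The first theorem answers the first question.

\begin{theorem}\label{thm:uniform}
There exists $\alpha=\alpha(n,r)\in(0,1)$ such that every solution of \eqref{S} of rank $r$ with $t\ge1$ has the following properties, with $C=C(M,g,r)$.
\begin{itemize}
\item[(i)] $|\phi|\le Ct$ in $M$, and for all $x\in M$ and $\rho>0$
\[
\int_{B_\rho(x)}|\nabla\phi|^2+|F_\nabla|^2\le Ct^2\rho^{\,n-2+2\alpha}.
\]
\item[(ii)] For every smooth vector field $\xi$, the ordered eigenvalues of $\phi(\xi)/t$ are bounded in $C^{0,\alpha}(M)$ by $C\|\xi\|_{C^1}$.
\item[(iii)] $|\nabla\phi|+|F_\nabla|\le Ct^{2-\alpha}$ in $M$.
\end{itemize}
\end{theorem}

By (iii), the components of $\phi/t$ commute up to $O(t^{-\alpha})$ at every point, including the points where the curvature concentrates. This corresponds to the pointwise bound on $u_iu_j$ in \cite[Theorem 1.1]{SZ}. Our exponent $\alpha$ is not optimal.

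\subsection{Main results: the limit and its singular set}

We first say what kind of object the limit is.

\begin{definition}\label{def:multi}
An \emph{$r$-valued $1$-form} $\mf a$ assigns to each $x$ an unordered $r$-tuple $a_1(x),\dots,a_r(x)$ of real covectors, with repetitions allowed. Distances between tuples are minimized over permutations. We put $|\mf a|^2=\sum|a_i|^2$, and denote by $\#\mf a(x)$ the number of distinct values at $x$.

A point is \emph{regular} if, near it, $\mf a$ consists of smooth closed and coclosed $1$-forms which are pairwise distinct at every point and have constant multiplicities. The remaining points form the closed \emph{singular set} $Z(\mf a)$.

We say that $\psi_j\to\mf a$ \emph{uniformly} if
\[
\sup_x\,\inf\,\big|\psi_j(x)-\diag(a_1(x),\dots,a_r(x))\big|\to0,
\]
where the infimum is over the unitary frames of the fibre at $x$.
\end{definition}

\begin{theorem}\label{thm:limit}
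Let $(V_j,\nabla_j,\phi_j)$ be solutions of \eqref{S} of rank $r$ with $t_j=\|\phi_j\|_{L^2}\to+\infty$. Along a subsequence, $\psi_j=\phi_j/t_j$ converges uniformly on $M$ to an $r$-valued $1$-form $\mf a$ of class $C^{0,\alpha}$, with $\int_M|\mf a|^2=1$. The set $Z=Z(\mf a)$ has Hausdorff dimension at most $n-2$. There is an integer $q\le r$ such that $\#\mf a=q$ in $M\setminus Z$ and $\#\mf a<q$ on $Z$.
\end{theorem}

\subsection{Main results: decoupling and convergence of the connections}

We keep the subsequence of Theorem \ref{thm:limit}. Locally in $M\setminus Z$, let $a_1,\dots,a_q$ be the distinct sheets of $\mf a$ and $m_1,\dots,m_q$ their multiplicities.

\begin{theorem}\label{thm:decouple}
We have $\int_{M\setminus Z}\sum_l m_l|\nabla a_l|^2<\infty$. Let $U\Subset M\setminus Z$. For large $j$, the fibres of $V_j|_U$ have a smooth orthogonal decomposition indexed by the sheets, with summands of dimensions $m_l$. The corresponding projections $P_{j,l}$ satisfy $\sup_U|\psi_j-\sum_l a_lP_{j,l}|\to0$, and for every $k\ge0$ there are $c,C>0$ such that
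\[
|\nabla_j^{k+1}P_{j,l}|+\big|\nabla_j^k[\phi_j,P_{j,l}]\big|\le Ce^{-ct_j}\qquad\text{in $U$.}
\]
If $q=r$, then also $|\nabla_j^kF_{\nabla_j}|\le Ce^{-ct_j}$ in $U$. In this case a subsequence of $(\nabla_j,\psi_j)$ converges modulo gauge in $C^\infty_{\rm loc}(M\setminus Z)$ to a pair $(\nabla_\infty,\psi_\infty)$. The connection $\nabla_\infty$ is flat, and $\psi_\infty$ has parallel eigenlines with eigenvalues $a_1,\dots,a_r$.
\end{theorem}

\begin{corollary}\label{cor:lowrank}
The condition $q=r$ is automatic in the following cases:
\begin{itemize}
\item $r=2$ and $\tr\phi_j=0$, in any dimension;
\item $r=3$ and $b_1(M)=0$.
\end{itemize}
\end{corollary}

Thus the full conclusion of Taubes' theorem holds, for instance, for all flat $SL(3,\Cx)$ connections on rational homology spheres.

\begin{remark}
When $q<r$, the connections need not converge in $M\setminus Z$. On a Riemann surface, take the traceless rank two solutions $(\nabla_j,\phi_j')$ of \cite{MSWW}, whose curvature is unbounded. Put $\phi_j=\phi_j'+s_j\theta\,\mathrm{Id}$, where $\theta\neq0$ is a harmonic $1$-form and $s_j/\|\phi_j'\|_{L^2}\to+\infty$. Then $q=1$ and $Z=\emptyset$. We do not describe the behaviour at lower order inside a summand with $m_l>1$. We also point out that \cite{T1,T2} allow certain non-flat complex connections, which are not considered here.
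\end{remark}

Here is the strategy for Theorem \ref{thm:uniform}, on which the rest depends. We may remove the trace of $\phi$. As long as the frequency stays above a small threshold, $\phi$ decays like a power of the radius. Once it falls below the threshold, it is small at all nearby points and all smaller radii. We show that the spectrum is then almost constant, so it has a gap. A gap splits the solution into two of lower rank, and the inductive hypothesis applies.

The frequency function was brought into gauge theory by Taubes \cite{T1}. Exponential decoupling goes back to \cite{Simp,Moc} in the holomorphic setting, and to \cite{Par} for Dirac-type equations. Local reduction to a simpler target appears in \cite{GS}, and induction on the number of sheets after subtracting their mean is due to Almgren \cite{Alm}.

\subsection*{Structure of the paper and some notation}
Section \ref{sec:prel} contains the basic identities and the monotonicity formula. The splitting result is proved in Section \ref{sec:split}. Theorems \ref{thm:uniform}, \ref{thm:limit} and \ref{thm:decouple} are proved in Sections \ref{sec:holder}, \ref{sec:blow} and \ref{sec:conv}, respectively.

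Endomorphisms carry the product $\langle Y,Y'\rangle=\operatorname{Re}\tr(YY'^*)$, for which $[\phi_a,\cdot\,]$ is self-adjoint. We write $\Delta=-\nabla^*\nabla$, and sum over repeated frame indices $a,b,c$. Balls are geodesic balls. In Sections \ref{sec:prel}--\ref{sec:holder}, constants depend only on $n$ and $r$ unless otherwise stated.

\section{Preliminaries}\label{sec:prel}

We call a metric on $\R^n$ \emph{$\kappa$-flat} if it is within $\kappa$ of the Euclidean one in $C^6$. In Sections \ref{sec:prel}--\ref{sec:holder} we work in balls of radius at most $10$ of such a metric, with $\kappa$ small in terms of $n$ and $r$. Let $\xi_1,\dots,\xi_n$ be the orthonormal frame obtained from the coordinate frame by the Gram--Schmidt process. Its first three covariant derivatives are $O(\kappa)$. We set
\[
\phi_a=\phi(\xi_a),\qquad S_{ab}=(\nabla_a\phi)_b,\qquad e=\sum_{a,b}|S_{ab}|^2+|F_{ab}|^2 .
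\]
System \eqref{S} says that $S_{ab}=S_{ba}$, $S_{aa}=0$ and $F_{ab}=-[\phi_a,\phi_b]$.

For $\rho\le1$, a \emph{dilation} is the change of variables $y\mapsto x+\rho y$ together with $g\mapsto\rho^{-2}g$. It preserves \eqref{S} and $\kappa$-flatness, and it multiplies $|\phi|$ by $\rho$ and $e$ by $\rho^4$. After a dilation, a small ball of any Riemannian manifold is a ball of a $\kappa$-flat metric.

The form $\tr\phi$ is closed and coclosed. Moreover $(\nabla,\phi-r^{-1}\tr\phi\,\mathrm{Id})$ is again a solution, which we call the \emph{traceless part}.

\subsection{Basic identities and the intrinsic scale}

\begin{lemma}
Every solution satisfies
\begin{equation}\label{bochner}
(\Delta\phi)_a=[\phi_b,[\phi_b,\phi_a]]+\Ric_{ab}\phi_b,\qquad \tfrac12\Delta|\phi|^2=e+\Ric_{ab}\langle\phi_a,\phi_b\rangle .
\end{equation}
The tensor $T_{ab}=\langle S_{ac},S_{bc}\rangle+\langle F_{ac},F_{bc}\rangle-\frac12e\,\delta_{ab}$ satisfies
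\begin{equation}\label{stress}
|\dv T|\le C\kappa|\phi|\sqrt e .
\end{equation}
\end{lemma}

\begin{proof}
We have $\nabla_bS_{ba}=\nabla_bS_{ab}=[F_{ba},\phi_b]+\Ric_{ab}\phi_b$, which gives \eqref{bochner}. Up to terms $O(\kappa|\phi|\sqrt e)$,
\begin{align*}
\langle\nabla_aS_{ac},S_{bc}\rangle&=-\langle F_{ac},[\phi_a,S_{bc}]\rangle=\tfrac14\pa_b|F|^2,\\
\langle S_{ac},\nabla_aS_{bc}\rangle&=\tfrac12\pa_b|S|^2-\langle[\phi_c,S_{ac}],F_{ab}\rangle,\\
\langle\nabla_aF_{ac},F_{bc}\rangle&=-\langle[\phi_a,S_{ac}],F_{bc}\rangle=\langle[\phi_c,S_{ac}],F_{ab}\rangle,\\
\langle F_{ac},\nabla_aF_{bc}\rangle&=\tfrac14\pa_b|F|^2 .
\end{align*}
Here $|F|^2=\sum_{a,b}|F_{ab}|^2$, and the last line is the Bianchi identity. The four lines add up to $\frac12\pa_be$.
\end{proof}

In a $D$-parallel frame over a ball, the Hermitian metric is a positive matrix $h$, and
\begin{equation}\label{flatframe}
\phi=-\tfrac12h^{-1}dh,\qquad\nabla=d+\tfrac12h^{-1}dh,\qquad\dv(h^{-1}dh)=0 .
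\end{equation}
The last equation says that $h$ is a harmonic map into $\mathcal P=GL(r,\Cx)/U(r)$, a complete simply connected manifold of non-positive curvature. Conversely, every such harmonic map gives a solution through \eqref{flatframe}.

We define
\[
H(x,\rho)=\rho^{1-n}\int_{\pa B_\rho(x)}|\phi|^2,\qquad E(x,\rho)=\rho^{2-n}\int_{B_\rho(x)}e,\qquad N(x,\rho)=\frac{E(x,\rho)}{H(x,\rho)} .
\]
The normalization $\beta\rho^2H=1$ of \cite{SZ} corresponds here to $\rho\sim1/|\phi|$. Below this radius the system is uniformly elliptic in the usual sense.

\begin{lemma}\label{lem:scale}
Let $|\phi|\le\mu$ in $B_\rho(x)$, with $\rho\le\min\{1,1/\mu\}$. Then $|\nabla^k\phi|\le C_k\mu\rho^{-k}$ in $B_{\rho/2}(x)$, and
\begin{equation}\label{pointwise}
\rho^4e(x)\le C\big(\rho^2E(x,\rho)\big)^{2/(n+2)} .
\end{equation}
For $k>3$ the constant $C_k$ may depend on higher derivatives of $g$.
\end{lemma}

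\begin{proof}
After a dilation, $\rho=1$ and $\mu\le1$. Choose the frame in \eqref{flatframe} so that $h(x)=\mathrm{Id}$. Then $\|h-\mathrm{Id}\|_{C^1(B_1)}\le C\mu$ and $\Delta h=\pa_ah\,h^{-1}\pa_ah$. By $L^p$ and Schauder estimates, $\|h-\mathrm{Id}\|_{C^{k+1}(B_{1/2})}\le C_k\mu$, which is the first claim. In particular $\sqrt e$ is bounded and Lipschitz in $B_{1/2}(x)$, with universal constants. Hence $\int_{B_{1/2}(x)}e\ge c\,e(x)^{(n+2)/2}$.
\end{proof}

\subsection{Monotonicity formulae}

By \eqref{bochner}, $\Delta|\phi|^2\ge-C\kappa|\phi|^2$. We test this inequality with $\rho^2-\dist(x,\cdot)^2$ and use the local maximum principle. We also test \eqref{bochner} with a cut-off function. The results are
\begin{equation}\label{submean}
\sup_{B_{\rho/2}(x)}|\phi|^2\le C\rho^{-n}\int_{B_\rho(x)}|\phi|^2\le CH(x,\rho),\qquad E(x,\rho/2)\le CH(x,\rho).
\end{equation}

\begin{proposition}\label{prop:almgren}
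Let the solution be defined on $\overline{B_R(x)}$, with $\phi\not\equiv0$ there. Then, for $0<\rho\le R$, we have $H=H(x,\rho)>0$ and
\begin{align}
\frac{d}{d\rho}\log H&=\frac{2N}{\rho}+O(\kappa\rho),\label{derH}\\
\frac{dN}{d\rho}&\ge\frac{2\rho^{2-n}}{H}\int_{\pa B_\rho(x)}\Big|\nabla_\nu\phi-\frac N\rho\phi\Big|^2-C\kappa\rho\,(N+1).\label{derN}
\end{align}
In particular $e^{C\kappa\rho^2}(N+1)$ is non-decreasing.
\end{proposition}

\begin{proof}
Let $I=\rho^{2-n}\int_{\pa B_\rho}\langle\phi,\nabla_\nu\phi\rangle$. By \eqref{bochner} and \eqref{submean}, $I=E+O(\kappa\rho^2)H$. Also $H'=2I/\rho+O(\kappa\rho)H$, and \eqref{derH} follows wherever $H>0$.

The gradient $Y$ of $\frac12\dist(x,\cdot)^2$ satisfies $\nabla Y=\mathrm{Id}+O(\kappa\rho^2)$ in $B_\rho$. We integrate $\dv(TY)$ over $B_\rho$, using $\tr T=(1-\frac n2)e$ and $T_{\nu\nu}\ge|\nabla_\nu\phi|^2-\frac e2$. With \eqref{stress} and \eqref{submean}, this gives
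\[
E'\ge2\rho^{2-n}\int_{\pa B_\rho}|\nabla_\nu\phi|^2-C\kappa\rho(E+H).
\]
Since $N'=(E'-NH')/H$ and
\[
\rho^{2-n}\int_{\pa B_\rho}|\nabla_\nu\phi|^2-\frac{NI}{\rho}=\rho^{2-n}\int_{\pa B_\rho}\Big|\nabla_\nu\phi-\frac N\rho\phi\Big|^2+\frac{N(I-E)}{\rho},
\]
we obtain \eqref{derN} wherever $H>0$.

By \eqref{submean}, the set where $H>0$ is an interval $(\rho_0,R]$. There $N$ is bounded, so $H$ is bounded below by a multiple of a power of $\rho$. Hence $\rho_0=0$.
\end{proof}

\begin{lemma}\label{lem:spread}
If $N(x,4)\le\eps\le1$, then $N(y,\rho)\le C(\eps+\kappa)$ for all $y\in\overline{B_1(x)}$ and $\rho\le3$. If moreover $\eps+\kappa$ is small, then $\phi$ has no zero in $\overline{B_1(x)}$.
\end{lemma}

\begin{proof}
We have $E(y,3)\le CE(x,4)$. The frequency at $x$ is bounded at all radii, so \eqref{submean} and \eqref{derH} give $H(y,3)\ge c\int_{B_2(x)}|\phi|^2\ge cH(x,4)$. Thus $N(y,3)\le C\eps$, and the first claim follows by monotonicity.

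If $\phi(y)=0$, then $H(y,\rho)=O(\rho^2)$ as $\rho\to0$. This contradicts \eqref{derH} when $N(y,\cdot)\le1/2$.
\end{proof}

\section{Decay estimates I: splitting along a spectral gap}\label{sec:split}

In this section $\xi$ is a unit vector field with constant coefficients in the frame $\xi_a$, and $X=\phi(\xi)$.

\begin{proposition}\label{prop:split}
There is $\eps_0>0$ such that, for every $K\ge1$, there exist $\Lambda_0,c,C>0$ with the following property. Let $\Lambda\ge\Lambda_0$ and $\tau\in\R$. Suppose that, at every point of $B_1(x)$,
\[
|\phi|\le K\Lambda,\qquad\sqrt e\le\eps_0\Lambda^2,
\]
and that $X$ has eigenvalues on both sides of $\tau$ but none in $(\tau-\Lambda,\tau+\Lambda)$. Let $\pi$ be the spectral projection of $X$ associated with $(\tau,+\infty)$. Then:
\begin{itemize}
\item[(i)] $|\nabla\pi|+|[\phi,\pi]|\le Ce^{-c\Lambda}$ in $B_{1/2}(x)$. The same holds for the covariant derivatives of any order $k$ of $\nabla\pi$ and $[\phi,\pi]$, with constants depending also on $k$ and on the derivatives of $g$.
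\item[(ii)] Over $B_c(x)$ there is a Hermitian metric $h'$ on $V$, and a solution $(\nabla',\phi')$ for $h'$ which is the orthogonal direct sum of two solutions of lower rank. If $\Pi$ is the projection on the first summand, then in $B_c(x)$
\[
|h^{-1}h'-\mathrm{Id}|+|\Pi-\pi|+|\phi'-\phi|+|\nabla'\phi'-\nabla\phi|+|F_{\nabla'}-F_\nabla|\le Ce^{-c\Lambda}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
On $\operatorname{End}V$ put $\Phi_a=[\phi_a,\cdot\,]$. Then $D_a=\nabla_a+\Phi_a$ has formal adjoint $D_a^*=-\nabla_a+\Phi_a$. Since $S_{aa}=0$,
\[
L:=D^*D=-\Delta+\Phi_a\Phi_a .
\]
Let $\omega=D\pi$. Its self-adjoint part is $\nabla\pi$ and its skew-adjoint part is $[\phi,\pi]$. Flatness gives $D\omega=0$. We take $\Lambda_0$ large in terms of $K$ and $\eps_0$. The constants in Steps 1 and 2, up to \eqref{agmon}, do not depend on $K$ or $\eps_0$.

\medskip
\noindent\textbf{Step 1)} \emph{We have}
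\begin{equation}\label{coclosed}
|D^*\omega|\le C\eps_0\Lambda|\omega|+C\Lambda^{-1}|\nabla\omega| .
\end{equation}
We split endomorphisms into diagonal and off-diagonal blocks with respect to $\pi$. By the gap,
\begin{equation}\label{gap}
|[X,Y]|\ge2\Lambda|Y|\qquad\text{for every off-diagonal $Y$.}
\end{equation}
Applying $D$ to $\pi^2=\pi$ shows that $\omega$ is off-diagonal. Applying $D$ to $[X,\pi]=0$ gives $[X,\omega]=-[DX,\pi]$. Since $|DX|\le\sqrt e+C|\phi|\le2\eps_0\Lambda^2$, we get $|\omega|\le\eps_0\Lambda$.

Next we use the product rule
\[
L(YY')=(LY)Y'+Y(LY')-2(\nabla_aY)(\nabla_aY')+2(\Phi_aY)(\Phi_aY').
\]
Applied to $\pi^2=\pi$, it bounds the diagonal blocks of $L\pi$ by $C|\omega|^2\le C\eps_0\Lambda|\omega|$. Applied to $[X,\pi]=0$, it gives
\[
|[X,L\pi]|\le|[LX,\pi]|+C\eps_0\Lambda^2|\omega| .
\]
By \eqref{bochner}, $LX=-\phi(\Ric\xi+\Delta\xi)-2(\nabla_a\phi)(\nabla_a\xi)$. Moreover $|[\phi,\pi]|\le|\omega|$ and $[\nabla\phi,\pi]=\nabla[\phi,\pi]-[\phi,\nabla\pi]$. Therefore $|[LX,\pi]|\le C|\nabla\omega|+CK\Lambda|\omega|$. Now \eqref{gap} bounds the off-diagonal blocks of $L\pi=D^*\omega$, and \eqref{coclosed} follows.

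\medskip
\noindent\textbf{Step 2)} \emph{Proof of (i).} Let $\zeta$ be a compactly supported $1$-form with values in $\operatorname{End}V$. The commutators $[D_a^*,D_b]$ are operators of order zero and of size $O(\sqrt e+\kappa)$. Integrating $\langle D_a\zeta_b,D_b\zeta_a\rangle$ by parts twice, we find
\[
\int|D\zeta|^2+|D^*\zeta|^2\ge\int|\nabla\zeta|^2+\sum_a|\Phi_a\zeta|^2-C\eps_0\Lambda^2|\zeta|^2 .
\]
Take $\zeta=\eta\omega$, with $\eta$ a Lipschitz function compactly supported in $B_1(x)$. This form is off-diagonal, so $\sum_a|\Phi_a\zeta|^2\ge4\Lambda^2|\zeta|^2$. With $D\omega=0$ and \eqref{coclosed}, we obtain
\[
\int|\nabla(\eta\omega)|^2+4\Lambda^2\eta^2|\omega|^2\le C\int|d\eta|^2|\omega|^2+\eps_0\Lambda^2\eta^2|\omega|^2+\Lambda^{-2}|\nabla(\eta\omega)|^2 .
\]
We now fix $\eps_0$ so small that the last two terms can be absorbed. Then
\begin{equation}\label{agmon}
\Lambda^2\int\eta^2|\omega|^2\le C_0\int|d\eta|^2|\omega|^2 .
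\end{equation}
Choose $\eta=\chi e^{-\gamma\Lambda\dist(x,\cdot)}$, where $\chi$ is a cut-off equal to $1$ in $B_{7/8}(x)$ and $4C_0\gamma^2=1$. Since $|\omega|\le\eps_0\Lambda$, this yields $\int_{B_{3/4}(x)}|\omega|^2\le Ce^{-\gamma\Lambda/4}$.

The projection $\pi$ is a fixed smooth function of the bounded matrix $(X-\tau)/\Lambda$. Hence Lemma \ref{lem:scale} gives $|\nabla^k\omega|\le C_k\Lambda^{k+1}$ in $B_{3/4}(x)$. Interpolation on balls of radius $1/(K\Lambda)$ proves (i).

\medskip
\noindent\textbf{Step 3)} \emph{Proof of (ii).} Let $c_1$ be the exponent for $k=0$ in (i). Let $\Pi$ be the $D$-parallel endomorphism with $\Pi(x)=\pi(x)$; it is a projection. Along geodesics from $x$, the function $|\Pi-\pi|$ has derivative at most $2K\Lambda|\Pi-\pi|+|\omega|$. With $\sigma=\min\{1/4,c_1/(4K)\}$, Gronwall's lemma gives
\[
|\Pi-\pi|\le Ce^{-c_1\Lambda/2}\qquad\text{in $\overline{B_\sigma(x)}$.}
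\]
So $V_1=\operatorname{im}\Pi$ and $V_2=\ker\Pi$ are flat subbundles, and the metric $h|_{V_1}\oplus h|_{V_2}$ is within distance $Ce^{-c_1\Lambda/2}$ of $h$.

We use two classical facts about maps into a complete simply connected manifold of non-positive curvature. The Dirichlet problem for harmonic maps with smooth data has a smooth solution \cite{Ham}, and the distance between two harmonic maps is subharmonic \cite{SY}. By the first, $V_i$ has a harmonic metric $h_i'$ over $\overline{B_\sigma(x)}$ which equals $h|_{V_i}$ on the boundary. Then $h'=h_1'\oplus h_2'$ is harmonic, and by the second fact
\[
\dist_{\mathcal P}(h,h')\le Ce^{-c_1\Lambda/2}\qquad\text{in $B_\sigma(x)$.}
\]
The solution $(\nabla',\phi')$ defined by $h'$ is a direct sum.

It remains to compare derivatives. Let $y\in B_{\sigma/2}(x)$. Dilate the ball of centre $y$ and radius $1/(K\Lambda)$ to unit size, and choose a parallel frame with $h(y)=\mathrm{Id}$. On this ball $h$, and hence $h'$, stays at bounded distance from $\mathrm{Id}$. The inequality $\Delta\dist_{\mathcal P}(h',\mathrm{Id})^2\ge2|dh'|^2$ bounds $\phi'$ locally in $L^2$, and \eqref{submean} bounds it locally in $L^\infty$. As in Lemma \ref{lem:scale}, $h$ and $h'$ are then bounded in $C^3$ near $y$. By interpolation, $h-h'$ is exponentially small in $C^2$ there. Scaling back costs only powers of $\Lambda$, and (ii) follows from \eqref{flatframe}.
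\end{proof}

\section{Uniform H\"older bounds and decay estimates II}\label{sec:holder}

Theorem \ref{thm:uniform} follows from a local statement.

\begin{proposition}\label{prop:morrey}
There are $\alpha_r\in(0,1]$ and $\kappa_r,C>0$ with the following property. If $\kappa\le\kappa_r$, every solution of rank $r$ in $B_1(x)$ with $|\phi|\le\mu$ satisfies
\[
E(x,\rho)\le C\mu^2\rho^{2\alpha_r}\qquad\text{for $0<\rho\le1/4$.}
\]
\end{proposition}

We argue by induction on $r$. For $r=1$, $\phi$ is a harmonic $1$-form, and linear estimates give $\alpha_1=1$. Let $r\ge2$, assume the statement in all lower ranks, and put $\alpha'=\min_{r'<r}\alpha_{r'}$. The density $e$ is the sum of that of the traceless part and of $|\nabla\tr\phi|^2/r$. We may therefore assume $\tr\phi=0$ until the proposition is proved.

Let $\lambda(y)\in\R^{nr}$ list the ordered eigenvalues of $\phi_1(y),\dots,\phi_n(y)$. Ordered eigenvalues are $1$-Lipschitz functions of a self-adjoint matrix, so
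\begin{equation}\label{kato}
|\lambda|=|\phi|,\qquad|d\lambda|\le\sqrt e+C\kappa|\phi|\quad\text{a.e.}
\end{equation}
Put $\delta=(4r\sqrt{nr})^{-1}$. We call a ball $B_s(y)$ \emph{good} if $\phi(y)\ne0$ and
\[
|\lambda(z)-\lambda(y)|\le\delta|\phi(y)|\qquad\text{for all $z\in B_s(y)$.}
\]

\begin{lemma}\label{lem:good}
There is $\eps_1>0$ with the following property. Let $B_s(y)$ be good, with $s\le1$, and suppose that $E(z,\rho)\le\eps_1|\phi(y)|^2$ whenever $B_\rho(z)\subset B_s(y)$. Then
\[
E(y,\rho)\le C|\phi(y)|^2(\rho/s)^{2\alpha'}\qquad\text{for $0<\rho\le s$.}
\]
\end{lemma}

\begin{proof}
Dilate so that $s=2$, and let $m=|\phi(y)|$. By the assumption on $E$, it suffices to consider $\rho$ below a fixed constant.

Some $\phi_a(y)$ has norm at least $m/\sqrt n$. It is traceless, so its spectrum has diameter at least $m/\sqrt{nr}$. Hence two consecutive eigenvalues differ by at least $4\delta m$. Let $\tau$ be their midpoint, and set $\Lambda=\delta m$ and $K=2/\delta$. Since the ball is good, $|\phi|\le K\Lambda$ in $B_2(y)$, and $X=\phi_a$ satisfies the gap condition of Proposition \ref{prop:split} there. We may assume $\Lambda_0\ge1$.

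If $\Lambda\le\Lambda_0$, then Lemma \ref{lem:scale} gives $e\le Cm^2$ in $B_1(y)$, and we are done. Otherwise we use \eqref{pointwise} at the radius $1/(2m)$, which gives $e\le C\eps_1^{2/(n+2)}m^4$ in $B_1(y)$. For small $\eps_1$ this is at most $\eps_0^2\Lambda^4$, so Proposition \ref{prop:split}(ii) applies. The inductive hypothesis, applied to the two summands of $(\nabla',\phi')$ in $B_c(y)$, yields
\[
E(y,\rho)\le Cm^2\rho^{2\alpha'}+Ce^{-c\Lambda}\rho^2\le Cm^2\rho^{2\alpha'}\qquad\text{for $\rho\le c/4$.}\qedhere
\]
\end{proof}

Every point where $\phi\neq0$ is the centre of a good ball, whose radius may depend on the solution. When the frequency is small, this radius is bounded below.

\begin{lemma}\label{lem:epsreg}
There is $\eps_2>0$ such that, if $N(x,4)\le\eps_2$ and $\kappa\le\eps_2$, then
\[
E(x,\rho)\le C|\phi(x)|^2\rho^{2\alpha'}\qquad\text{for $0<\rho\le1/16$.}
\]
\end{lemma}

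\begin{proof}
By Lemma \ref{lem:spread}, $\phi\ne0$ in $\overline{B_1(x)}$, and $N(w,\rho)\le C\eps_2$ for $w\in\overline{B_1(x)}$ and $\rho\le3$. Let $B_s(z)\subset B_1(x)$ be a good ball. If $B_\rho(w)\subset B_s(z)$, then
\[
E(w,\rho)=N(w,\rho)H(w,\rho)\le C\eps_2|\phi(z)|^2 .
\]
For small $\eps_2$, Lemma \ref{lem:good} applies, and we get
\begin{equation}\label{both}
E(z,\rho)\le C|\phi(z)|^2\min\big\{\eps_2,(\rho/s)^{2\alpha'}\big\}\qquad\text{for $\rho\le s$.}
\end{equation}
It is thus enough to show that $B_{1/16}(x)$ is good.

For $y\in\overline{B_1(x)}$, let $s(y)$ be the largest $s\le1/16$ for which $B_s(y)$ is good. By continuity and compactness, $\inf s>0$. Suppose that $s(x)<1/16$, and start from $y=x$. As long as some $z\in B_{2s(y)}(y)$ has $s(z)<s(y)/2$, replace $y$ by $z$. The total displacement is less than $1/4$, and the process stops because $\inf s>0$. We obtain $y\in B_{1/4}(x)$ such that, with $s=s(y)<1/16$,
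\[
s(z)\ge s/2\qquad\text{for all $z\in B_{2s}(y)$.}
\]
Let $m=|\phi(y)|$. By \eqref{submean}, \eqref{derH} and the bound on the frequency,
\[
\sup_{B_{3s}(y)}|\phi|^2\le CH(y,6s)\le CH(y,s)\le Cm^2 .
\]
We apply \eqref{both} to the good balls $B_{s/2}(z)$, and bound the minimum by the geometric mean. With \eqref{kato}, this gives
\[
\rho^{2-n}\int_{B_\rho(z)}|d\lambda|^2\le C\eps_2^{1/2}m^2(\rho/s)^{\alpha'}\qquad\text{for $z\in B_{2s}(y)$, $\rho\le s/2$.}
\]
By Morrey's lemma, the oscillation of $\lambda$ in $B_{3s/2}(y)$ is at most $C\eps_2^{1/4}m$. For small $\eps_2$ this is less than $\delta m$. Then $B_{3s/2}(y)$ is good, contrary to the definition of $s(y)$.
\end{proof}

\begin{proof}[Conclusion of the proof of Proposition \ref{prop:morrey}]
We may assume that $\phi\not\equiv0$ in $B_{1/2}(x)$. Let
\[
\rho_*=\sup\{\rho\le1/2:N(x,\rho)\le\eps_2\},
\]
with $\rho_*=0$ if the set is empty. Integrating \eqref{derH}, we find
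\[
H(x,\rho)\le C\mu^2\rho^{2\eps_2}\qquad\text{for $\rho_*\le\rho\le1/2$, $\rho>0$.}
\]
By \eqref{submean}, $E(x,\rho)\le C\mu^2\rho^{2\eps_2}$ for $\rho_*/2\le\rho\le1/4$. By inclusion of balls, the same holds for $\rho\ge\rho_*/64$.

If $\rho_*>0$, then $N(x,\rho_*)\le\eps_2$. We dilate $B_{\rho_*}(x)$ to radius $4$ and use Lemma \ref{lem:epsreg}. For $\rho\le\rho_*/64$ this gives
\[
E(x,\rho)\le CH(x,\rho_*)(\rho/\rho_*)^{2\alpha'}\le C\mu^2\rho_*^{2\eps_2}(\rho/\rho_*)^{2\alpha'} .
\]
The proposition holds with $\alpha_r=\min\{\eps_2,\alpha'\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Set $\alpha=2\alpha_r/(n+2)$. We cover $M$ by finitely many balls which are $\kappa_r$-flat after a fixed dilation. By \eqref{submean}, $|\phi|\le Ct$. Proposition \ref{prop:morrey} gives (i), even with the exponent $\alpha_r$. The eigenvalues of $\phi(\xi)$ have gradient at most $|\xi||\nabla\phi|+|\nabla\xi||\phi|$, so (ii) follows from Morrey's lemma. Finally, \eqref{pointwise} at the radius $\rho=c/t$ gives $e\le Ct^4\,t^{-4\alpha_r/(n+2)}$, which is (iii).
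\end{proof}

This proof is local. The same estimates hold on compact subsets of any open set where $|\phi|\le Ct$, uniformly for metrics in a smoothly convergent family.

\section{Blow-up and the singular set}\label{sec:blow}

We need a class of limits which is closed under splitting and blow-up.

\begin{definition}
Let $g$ be a smooth metric on an open set $U\subset\R^n$. An $r$-valued $1$-form $\mf a$ on $U$ is a \emph{limit of rank $r$} if it is the locally uniform limit of a locally bounded sequence $\psi_j=\phi_j/t_j$. Here $t_j\to+\infty$ are arbitrary numbers, and $(\nabla_j,\phi_j)$ solve \eqref{S} on open sets exhausting $U$, for metrics $g_j\to g$ in $C^\infty_{\rm loc}(U)$. The limit is \emph{traceless} if the $\phi_j$ can be chosen traceless.
\end{definition}

\begin{lemma}\label{lem:compact}
Every locally bounded sequence $\psi_j$ as above has a subsequence which converges to a limit $\mf a$ of class $C^{0,\alpha}_{\rm loc}$. Moreover $\sqrt{e_j}=o(t_j^2)$ locally uniformly.
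\end{lemma}

\begin{proof}
We use the local form of Theorem \ref{thm:uniform}. Part (iii) gives the last claim, so the commutators of the components of $\psi_j$ tend to zero. For constant $\xi\in\R^n$, the ordered eigenvalues of $\psi_j(x)(\xi)$ are uniformly H\"older in $x$ and Lipschitz in $\xi$. Along a subsequence they converge locally uniformly in $(x,\xi)$.

Let $x_j\to x$. In unitary frames, every limit point of $\psi_j(x_j)$ is a commuting family of self-adjoint matrices. It is therefore conjugate to some $\diag(a_1,\dots,a_r)$. The polynomial $\prod_i(z-a_i(\xi))$ in $(z,\xi)$ depends only on $x$, and it determines the unordered tuple $\mf a(x)$.

Given $x$ and $y$, there is a unit vector $\xi$ such that
\[
|(a_i(x)-a_k(y))(\xi)|\ge c(n,r)\,|a_i(x)-a_k(y)|\qquad\text{for all $i,k$.}
\]
Indeed, each of these $r^2$ conditions excludes only a thin band of the sphere. Matching the two tuples by the order of their values on $\xi$ shows that $\mf a$ is H\"older continuous. The previous paragraph then gives locally uniform convergence.
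\end{proof}

\begin{lemma}\label{lem:splitlimit}
Let $\mf a$ be a limit of rank $r$.
\begin{itemize}
\item[(i)] The mean $\bar a=r^{-1}\sum a_i$ is smooth, closed and coclosed, and $\mf a-\bar a$ is a traceless limit.
\item[(ii)] If $\#\mf a(x)\ge2$, then near $x$ the form $\mf a$ is the union of two limits of lower rank which have no common value at any point.
\item[(iii)] If $\#\mf a$ is constant near $x$, then $x$ is regular.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) holds because the closed and coclosed forms $\tr\psi_j$ converge locally uniformly.

For (ii), choose $\xi$ and $\tau$ so that the numbers $a_i(x)(\xi)$ avoid $\tau$ and lie on both sides of it. We dilate a small ball around $x$ to unit size. For large $j$, Proposition \ref{prop:split} applies with $\Lambda=ct_j$ and a fixed $K$, since $\sqrt{e_j}=o(t_j^2)$. By Lemma \ref{lem:compact}, the two summands of $\phi_j'/t_j$ converge along a subsequence. As $\phi_j'-\phi_j$ and $\Pi_j-\pi_j$ are exponentially small, their limits consist of the values of $\mf a$ with $a_i(\xi)>\tau$ and with $a_i(\xi)<\tau$, respectively.

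For (iii), we use (ii) repeatedly to write $\mf a$ near $x$ as a union of $\#\mf a(x)$ limits without common values. Since $\#\mf a$ is constant, each of them has a single value at every nearby point. That value is closed and coclosed by (i).
\end{proof}

\begin{lemma}\label{lem:tangent}
Let $\mf a\not\equiv0$ be a traceless limit on a connected set, with $\mf a(x)=0$. Choose coordinates in which $g(x)$ is Euclidean, and let $H(\rho)=\rho^{1-n}\int_{\pa B_\rho(x)}|\mf a|^2$. Then $H(\rho)>0$ for small $\rho$. Every sequence $\rho_k\to0$ has a subsequence along which
\[
\mf a_k(y)=H(\rho_k)^{-1/2}\,\mf a(x+\rho_ky)
\]
converges locally uniformly to a nonzero traceless limit $\mf b$ on Euclidean $\R^n$, homogeneous of some degree $\gamma>0$.
\end{lemma}

\begin{proof}
Suppose that $\mf a\not\equiv0$ in a small ball $B_R(y)$. By \eqref{submean}, the frequencies $N_j(y,2R)$ are bounded. Proposition \ref{prop:almgren} then shows that $\mf a$ cannot vanish identically near $y$. It follows that the interior of the zero set is closed, and hence empty. In particular the functions $N_j(x,\cdot)$ are uniformly bounded near $0$, and $H>0$.

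By Helly's theorem, along a subsequence $N_j(x,\cdot)$ converges pointwise to a function $N_\infty$ for which $e^{C\rho^2}(N_\infty+1)$ is non-decreasing. Let $\gamma=N_\infty(0^+)$. Passing to the limit in the integrated form of \eqref{derH}, we find
\begin{equation}\label{ratio}
H(R\rho)/H(\rho)\to R^{2\gamma}\qquad\text{as $\rho\to0$, for every $R>0$.}
\end{equation}
With \eqref{submean}, this shows that $\mf a_k$ is locally bounded.

We dilate the $j$-th solution by $\rho_k$ and divide it by $t_k'=\rho_kH(\rho_k)^{1/2}t_j$. We choose $j=j(k)$ so large that $t_k'\ge k$ and that the resulting field $\psi_k'$ is within $1/k$ of $\mf a_k$ in $B_k$. We can also arrange that the dilated metrics converge smoothly to the Euclidean one. By Lemma \ref{lem:compact}, a subsequence of $\psi_k'$, and hence of $\mf a_k$, converges to a traceless limit $\mf b$. By \eqref{ratio}, $R^{1-n}\int_{\pa B_R}|\mf b|^2=R^{2\gamma}$ for all $R$. Since $\mf b(0)=0$, we have $\gamma>0$.

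The error terms in \eqref{derH} and \eqref{derN} now tend to zero. By \eqref{derH} and monotonicity, the frequencies of $\psi_k'$ at the origin converge to $\gamma$, locally uniformly in $(0,+\infty)$. Integrating \eqref{derN}, we obtain
\[
\nabla_\nu\psi_k'-\frac{\gamma}{|y|}\,\psi_k'\to0\qquad\text{in $L^2_{\rm loc}(\R^n\setminus\{0\})$.}
\]
For a constant vector $\xi$ and an integer $p\ge1$, the functions $\tr\psi_k'(\xi)^p$ converge to $f=\sum_ib_i(\xi)^p$. So $y\cdot\nabla f=p\gamma f$ in the sense of distributions away from the origin. These functions determine $\mf b$, which is therefore homogeneous of degree $\gamma$.
\end{proof}

\begin{proposition}\label{prop:dim}
The singular set of every limit has Hausdorff dimension at most $n-2$.
\end{proposition}

\begin{proof}
We use induction on $r$. By Lemma \ref{lem:splitlimit}(i), the singular set is empty for $r=1$. For the same reason we may assume that $\mf a$ is traceless and not identically zero, on a connected set. Let $Z_0=\{\mf a=0\}$. Outside $Z_0$ we have $\#\mf a\ge2$. By Lemma \ref{lem:splitlimit}(ii), $Z(\mf a)\setminus Z_0$ is locally contained in the singular sets of two limits of lower rank. It remains to estimate $Z_0$, and we do so by Federer's dimension reduction \cite[Appendix A]{Sim}.

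Suppose that $\cH^s(Z_0)>0$ for some $s>n-2$. At $\cH^s$-almost every point of $Z_0$, the upper density of $Z_0$ with respect to $\cH^s_\infty$ is positive. Zero sets are upper semicontinuous under locally uniform convergence. Hence Lemma \ref{lem:tangent}, applied at such a point, gives a nonzero homogeneous limit $\mf b$ whose zero set has positive $\cH^s$ measure.

Let $W$ be the space of translations that leave $\mf b$ invariant. If $\dim W\le n-2$, we repeat the construction at a point $y\notin W$. The new blow-up is invariant under $W$. By the homogeneity of $\mf b$, it is also invariant in the direction of $y$. After finitely many steps we reach a nonzero limit $\mf b$ which is homogeneous of degree $\gamma>0$ and depends on one variable $y_1$.

On each half-space $\{\pm y_1>0\}$, its values have the form $|y_1|^\gamma v$ with constant covectors $v$. By Lemma \ref{lem:splitlimit}(iii), these forms are closed and coclosed. Closedness gives $dy_1\wedge v=0$, and coclosedness gives $v(\pa_1)=0$. So $v=0$ and $\mf b\equiv0$, a contradiction.
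\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Convergence and H\"older continuity follow from Theorem \ref{thm:uniform}(i) and Lemma \ref{lem:compact}. The normalization passes to the limit, and Proposition \ref{prop:dim} bounds the dimension of $Z$. A closed set with $\cH^{n-1}(Z)=0$ has connected and dense complement, so $\#\mf a$ equals a constant $q$ in $M\setminus Z$. Since $\#\mf a$ is lower semicontinuous, it is at most $q$ everywhere, and the set $\{\#\mf a=q\}$ is open. By Lemma \ref{lem:splitlimit}(iii), this set consists of regular points.
\end{proof}

\section{Decay estimates III and convergence of the connections}\label{sec:conv}

We write $Y_j\approx Y_j'$ if every covariant derivative of $Y_j-Y_j'$, including the one of order zero, is locally $O(e^{-ct_j})$ for some $c>0$. By Lemma \ref{lem:scale}, each derivative of $\psi_j$ grows at most like a power of $t_j$. We omit the index $j$ on projections.

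\begin{proof}[Proof of Theorem \ref{thm:decouple}]
Near a point of $M\setminus Z$, choose $\xi$ so that the numbers $a_l(\xi)$ are distinct. Let $\pi_l$ be the spectral projection of $\psi_j(\xi)$ for the eigenvalues close to $a_l(\xi)$. Uniform convergence gives $\psi_j-\sum a_l\pi_l\to0$. We apply Proposition \ref{prop:split}(i) to each gap, as in Lemma \ref{lem:splitlimit}, and obtain
\[
\nabla_j\pi_l\approx0,\qquad[\phi_j,\pi_l]\approx0 .
\]

To make the projections independent of $\xi$, consider
\[
Q_l=\sum_b\big(\psi_j(\xi_b)-a_l(\xi_b)\,\mathrm{Id}\big)^2 ,
\]
which does not depend on the orthonormal frame $\xi_b$. We have $Q_l\approx\sum_k\pi_kQ_l\pi_k$, and the right-hand side is uniformly close to $\sum_k|a_k-a_l|^2\pi_k$. Hence the spectral projection $\tilde P_l$ of $Q_l$ for the eigenvalues close to $0$ satisfies $\tilde P_l\approx\pi_l$. In particular $G=\sum_l\tilde P_l\approx\mathrm{Id}$. Set
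\[
P_l=G^{-1/2}\tilde P_lG^{-1/2}.
\]
The sum map $J:\bigoplus_l\operatorname{im}\tilde P_l\to V_j$ is an isomorphism with $JJ^*=G$, so $G^{-1/2}J$ is unitary. The $P_l$ are the projections on the images of the summands under this unitary map. They are therefore mutually orthogonal and add up to the identity. Each depends only on its sheet, and $P_l\approx\pi_l$. Covering $\overline U$ by finitely many balls proves the estimates on the projections.

Let $\theta_{j,l}=m_l^{-1}\tr(P_l\psi_j)$. By \eqref{S}, $d\theta_{j,l}\approx0$ and $d^*\theta_{j,l}\approx0$. Since $\theta_{j,l}\to a_l$ uniformly, elliptic estimates give convergence in $C^\infty_{\rm loc}$. Moreover $\nabla\theta_{j,l}\approx m_l^{-1}\tr(P_l\nabla_j\psi_j)$, and by the Cauchy--Schwarz inequality
\[
\sum_lm_l^{-1}|\tr(P_l\nabla_j\psi_j)|^2\le|\nabla_j\psi_j|^2 .
\]
With Theorem \ref{thm:uniform}(i), this bounds $\int_U\sum m_l|\nabla a_l|^2$ independently of $U$.

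Finally, let $q=r$. The $P_l$ have rank one, so $\psi_j\approx\sum_l\theta_{j,l}P_l$. Therefore
\[
F_{\nabla_j}=-t_j^2\,\psi_j\wedge\ps_j\approx0 ,
\]
and all covariant derivatives of $\psi_j$ are locally bounded. In radial gauges on small balls, the connection forms and the fields $\psi_j$ are then bounded in every $C^k$. The usual patching and diagonal argument \cite[Section 4.4.2]{DK} gives a subsequence which converges modulo gauge in $C^\infty_{\rm loc}(M\setminus Z)$. The limit connection is flat, the limits of the $P_l$ are parallel, and $\psi_\infty=\sum a_l\lim P_l$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lowrank}]
If $b_1(M)=0$, the harmonic forms $\tr\phi_j$ vanish. In both cases, then, $\mf a$ is traceless and nonzero, so $q\ge2$. This settles the case $r=2$.

Suppose that $r=3$ and $q=2$. The sheet of multiplicity one is a single-valued, bounded, closed and coclosed $1$-form $a$ on $M\setminus Z$. The other sheet is $-a/2$, so $a\not\equiv0$. Since $\cH^{n-1}(Z)=0$, there are cut-offs $\chi_k$ vanishing near $Z$, with $\chi_k\to1$ a.e.\ and $\int|d\chi_k|\to0$. Hence $a$ is weakly closed and coclosed on all of $M$. By Hodge theory $b_1(M)>0$, a contradiction.
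\end{proof}

\begin{thebibliography}{99}

\bibitem{Alm} F.~J. Almgren, \emph{Almgren's big regularity paper}, World Scientific, 2000.

\bibitem{BDM} C.~Breiner, B.~K. Dees and C.~Mese, \emph{Harmonic maps into Euclidean buildings and non-Archimedean superrigidity}, preprint, 2024.

\bibitem{Cor} K.~Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. 28 (1988), 361--382.

\bibitem{Don} S.~K. Donaldson, \emph{Twisted harmonic maps and the self-duality equations}, Proc. London Math. Soc. 55 (1987), 127--131.

\bibitem{DK} S.~K. Donaldson and P.~B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

\bibitem{GS} M.~Gromov and R.~Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992), 165--246.

\bibitem{Ham} R.~S. Hamilton, \emph{Harmonic maps of manifolds with boundary}, Lecture Notes in Math. 471, Springer, 1975.

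\bibitem{HW} A.~Haydys and T.~Walpuski, \emph{A compactness theorem for the Seiberg--Witten equation with multiple spinors in dimension three}, Geom. Funct. Anal. 25 (2015), 1799--1821.

\bibitem{He} S.~He, \emph{The behavior of sequences of solutions to the Hitchin--Simpson equations}, arXiv:2002.08109.

\bibitem{HWZ} S.~He, R.~Wentworth and B.~Zhang, \emph{$\mathbb Z/2$ harmonic $1$-forms, $\R$-trees, and the Morgan--Shalen compactification}, preprint, 2024.

\bibitem{Hit} N.~J. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. 55 (1987), 59--126.

\bibitem{KS} N.~Korevaar and R.~Schoen, \emph{Global existence theorems for harmonic maps to non-locally compact spaces}, Comm. Anal. Geom. 5 (1997), 333--387.

\bibitem{MSWW} R.~Mazzeo, J.~Swoboda, H.~Weiss and F.~Witt, \emph{Ends of the moduli space of Higgs bundles}, Duke Math. J. 165 (2016), 2227--2271.

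\bibitem{Moc} T.~Mochizuki, \emph{Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces}, J. Topol. 9 (2016), 1021--1073.

\bibitem{NTTV} B.~Noris, H.~Tavares, S.~Terracini and G.~Verzini, \emph{Uniform H\"older bounds for nonlinear Schr\"odinger systems with strong competition}, Comm. Pure Appl. Math. 63 (2010), 267--302.

\bibitem{Par} G.~J. Parker, \emph{Concentrating Dirac operators and generalized Seiberg--Witten equations}, preprint, 2023.

\bibitem{SY} R.~Schoen and S.-T. Yau, \emph{Compact group actions and the topology of manifolds with non-positive curvature}, Topology 18 (1979), 361--380.

\bibitem{Sim} L.~Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem{Simp} C.~T. Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. 3 (1990), 713--770.

\bibitem{SZ} N.~Soave and A.~Zilio, \emph{On phase separation in systems of coupled elliptic equations: asymptotic analysis and geometric aspects}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 34 (2017), 625--654; arXiv:1506.07779.

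\bibitem{T1} C.~H. Taubes, \emph{$PSL(2;\Cx)$ connections on $3$-manifolds with $L^2$ bounds on curvature}, Camb. J. Math. 1 (2013), 239--397; corrigendum, ibid. 3 (2015).

\bibitem{T2} C.~H. Taubes, \emph{Compactness theorems for $SL(2;\Cx)$ generalizations of the $4$-dimensional anti-self dual equations}, arXiv:1307.6447.

\bibitem{T3} C.~H. Taubes, \emph{The zero loci of $\mathbb Z/2$ harmonic spinors in dimension $2$, $3$ and $4$}, arXiv:1407.6206.

\bibitem{WZ} T.~Walpuski and B.~Zhang, \emph{On the compactness problem for a family of generalized Seiberg--Witten equations in dimension $3$}, Duke Math. J. 170 (2021), 3891--3934.

\end{thebibliography}

\end{document}
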